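\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\bA}{\mathbf A}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title{The Torsion of a Typical Hypertree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hypertrees are the $\Q$-acyclic $d$-complexes with a complete $(d-1)$-skeleton. Kalai's formula shows that their torsion is large on average, but it does not say whether a typical hypertree has any torsion at all. We prove that for every $d\ge2$ there is a constant $h_d>0$ such that almost all hypertrees $T$ on $n$ vertices satisfy $|H_{d-1}(T;\Z)|=\exp\bigl((h_d+o(1))\binom{n-1}{d}\bigr)$. The constant is the log-determinant of an explicit random tree. In particular, almost no hypertree is $\Z$-acyclic. The main tool is an anti-concentration theorem for the near-cocycles of a uniformly random hypertree.
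\end{abstract}

\section{Introduction}

How much torsion does a typical hypertree have? We first fix some notation. Throughout, $d\ge2$ is fixed, $k=d+1$ and $n\to\infty$. The $(d-1)$-faces and the $d$-faces of the simplex on $[n]$ are called \emph{ridges} and \emph{facets}, and $E$ is the set of all facets. A set of facets is identified with the complex obtained by adding the full $(d-1)$-skeleton. Put $N=\binom{n-1}{d}$, so that $|E|=nN/k$. A \emph{hypertree} is a set of $N$ facets whose boundaries are linearly independent over $\Q$. Let $\cT_n$ be the set of hypertrees. Kalai \cite{kalai} proved that
\begin{equation}\label{kalai}
\sum_{T\in\cT_n}|H_{d-1}(T;\Z)|^2=n^{\binom{n-2}{d}} .
\end{equation}
Since $|\cT_n|\le(en/k)^N$, the average summand is exponentially large in $N$. Linial, Meshulam and Rosenthal \cite{LMR} took this as an indication that most hypertrees are not $\Z$-acyclic. However, (\ref{kalai}) would allow all the torsion to sit on an exponentially small minority. Kahle and Newman \cite{KN} studied the determinantal measure, in which $T$ has weight $|H_{d-1}(T;\Z)|^2$, and M\'esz\'aros \cite{Mes} found the growth rate of the torsion under that measure; see also \cite{MP}. These weights suppress hypertrees of small torsion, however numerous they may be.

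Here $T$ is a \emph{uniformly} random element of $\cT_n$, and \emph{whp} means with probability tending to $1$. The answer involves a random tree $\TT$, whose vertices are again called ridges and facets. The function $\psi(z)=z/k+z/(e^z-1)$ is strictly convex, with $\psi(0)=1$ and $\psi'(0)<0$. Let $g$ be the positive solution of $\psi(g)=1$, and put
\[
\alpha=\frac gk,\qquad b=1-\alpha=\frac{g}{e^g-1},\qquad \ell=be^{-db}.
\]
Let $A$ be a Poisson$(g)$ variable conditioned to be positive, and let $B$ be an independent Poisson$(db)$ variable. A ridge of type $(A,B)$ has $B$ \emph{tail} slots. It also has one \emph{head} slot if $A=1$, and $A$ \emph{core} slots if $A\ge2$. A \emph{core facet} joins $k$ core slots, and a \emph{pendant facet} joins one head slot and $d$ tail slots. To build $\TT$, start with a root ridge $o$ of type $(A,B)$. Fill each vacant slot with a facet of the appropriate kind, whose other $d$ slots belong to new ridges. The new ridges have independent types, each biased by the number of slots of the required kind. Repeat indefinitely.

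\medskip\noindent{\bf Example:} For $d=2$ we have $g\approx2.149$. A fraction $\alpha\approx0.716$ of the triangles of $\TT$ are core triangles, and a fraction $\ell\approx0.161$ of the edges lie in a single triangle.
\medskip

Let $\partial$ be the ridge--facet incidence operator of $\TT$, and let $\mu$ be the expected spectral measure of $\partial\partial^*$ at $o$. Define $h_d=\frac12\int\log\lambda\,d\mu(\lambda)$.

\begin{theorem}\label{main}
For every $d\ge2$ we have $0<h_d<\infty$, and
\[
\frac{\log|H_{d-1}(T;\Z)|}{\binom{n-1}{d}}\longrightarrow h_d\qquad\text{in probability.}
\]
\end{theorem}

\begin{corollary}
For every $d\ge2$, the proportion of hypertrees that are $\Z$-acyclic tends to $0$.
\end{corollary}

The same therefore holds for contractible hypertrees, and for collapsible ones, as conjectured in \cite{LP2}.

The order of the torsion is the determinant of a sparse matrix. We show that $\TT$ is the local limit of $T$, and this bounds the determinant from above. It gives no lower bound, because a single singular value of size $e^{-cN}$ is locally invisible. To exclude such values we use the following result. Let $\partial$ now be the boundary map of the simplex, and let $\cB=\operatorname{Im}\partial^*\subset\R^E$ be the space of real $d$-coboundaries.

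\begin{theorem}\label{flat}
For every $\delta>0$ there are $K=K(\delta)$ and $\beta>0$ such that whp the following holds. Let $w\in\cB$ vanish on all but at most $\beta N$ facets of $T$. If $|w|>K$ on at least $\delta|E|$ facets of $E$, then $|w|>1$ on at least $(1-\delta)|E|$ facets of $E$.
\end{theorem}

The local limit is found in Section \ref{s:local}, and Theorem \ref{flat} is proved in Section \ref{s:flat}. The convergence in Theorem \ref{main} is established in Section \ref{s:hom}, and the positivity of $h_d$ in Section \ref{s:pos}. Section \ref{s:rem} lists some open questions. We omit integer parts where they do not matter. The letters $c,C$ denote positive constants that are independent of $n$ and may change from line to line.

\section{Local Structure of $T$}\label{s:local}

\subsection{Tools}

Hypertrees are the bases of a matroid. By Cryan, Guo and Mousa \cite{CGM}, if a function $f$ changes by at most $C$ when one facet is exchanged, then
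\begin{equation}\label{conc}
\Pr(|f(T)-\E f(T)|\ge a)\le2\exp(-a^2/2C^2N).
\end{equation}
The homogeneous polynomial $p(z)=\E\prod_{\sigma\in T}z_\sigma$ is log-concave on the positive orthant \cite{AOV}. Hence $p^{1/N}$ is concave, and by symmetry it is at most the average of the $z_\sigma$. Taking $z=1+n/k$ on $S$ and $z=1$ elsewhere gives
\begin{equation}\label{contain}
\Pr(S\subset T)\le(ek/n)^{|S|}\qquad\text{for all }S\subset E .
\end{equation}
The \emph{corank} of a multiset of facets is $N$ minus the rank of its boundaries.

\begin{claim}\label{repair}
Let $0\le r'\le r\le N$ and $r\ge1$. Let $\mathcal X$ be a family of multisets of $N-r'$ facets, each of corank at most $r$. Then at least $|\mathcal X|\,n^{r'}(r/ekN)^{2r}$ hypertrees share $N-r$ facets with a member of $\mathcal X$.
\end{claim}

\begin{proof}
The facets through a vertex are independent, so an independent set of $N-i$ facets spans at most $N-i$ of them. Thus at least $ni/k$ facets lie outside its span, as observed in \cite{LP2}. Consequently an independent $(N-r)$-subset of a member of $\mathcal X$ extends to at least $(n/k)^r$ hypertrees. Each hypertree arises from at most $\binom Nr(nN)^{r-r'}/(r-r')!\le(eN/r)^{2r}n^{r-r'}$ members of $\mathcal X$.
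\end{proof}

Complexes $X_n$ \emph{converge locally} to a random rooted tree if, in the ridge--facet incidence graph, the ball of any fixed radius around a uniform ridge converges in law to the ball around the root. In all our cases the mean degree converges to that of the limit, so the degrees are uniformly integrable. We recall some facts about such limits; see \cite{Bor,BLS,LP1}. Signs of incidences play no role on a tree, the adjacency operator of the limit is a.s.\ essentially self-adjoint, and the eigenvalue distribution of $\partial\partial^*$ on $X_n$ converges to the expected spectral measure at the root.

Let $x_u$ be the mass at $0$ of the spectral measure at a ridge $u$. Let $x_{u\to\sigma}$ be the same mass after the facet $\sigma\ni u$ is deleted. With $1/0=\infty$,
\begin{equation}\label{rec}
\frac1{x_u}=1+\sum_{\sigma\ni u}\Bigl(\sum_{u'\in\sigma\setminus u}x_{u'\to\sigma}\Bigr)^{-1},
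\end{equation}
and $x_{u\to\sigma}$ satisfies the same equation without the term of $\sigma$. Here and below $u'\in\sigma$ means that $u'$ is a ridge of $\sigma$.

The nonzero singular values of an integer matrix have product at least $1$. For the boundary matrix of $O(N)$ facets this gives L\"uck's estimate \cite{Luck}
\begin{equation}\label{luck}
\sum_{s_j\ne0}|\log s_j|=O(N).
\end{equation}
It follows that $\log\lambda$ is integrable on $(0,\infty)$ against the limiting measure, and that the corank of $X_n$ is $(\E x_o+o(1))N$. Moreover, let $P$ be the orthogonal projection onto the cocycles of $X_n$. Then $P(u,u)$, for a uniform ridge $u$, converges in law to $x_o$. Indeed $P\le\eta(\partial\partial^*+\eta)^{-1}$, and by (\ref{luck}) the normalized trace of the difference is small with $\eta$.

\subsection{The limit tree}

In $\TT$ the mean numbers of core, head and tail slots of $o$ are $g$, $b$ and $db$, and their sum is $k$. We have $\alpha(1-db)=g\psi'(g)>0$, so $db<1$. The \emph{descendants} of a ridge are the heads of the facets in its tail slots, together with their descendants. They form a subcritical branching process. Hence repeated collapses remove exactly the pendant facets, each through its head. In particular the kinds of facets and slots can be read off the unlabelled tree.

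Say that $\sigma$ \emph{freezes} $u$ if $x_{u'\to\sigma}=0$ for all $u'\in\sigma\setminus u$, and let $D_u$ be the number of facets freezing $u$. By (\ref{rec}), $x_u=0$ iff $D_u\ge1$. The next computation follows the method of \cite{BLS}.

\begin{claim}\label{mass}
(i) In any local limit that is a tree,
$\E[(D_o/k-1)1_{D_o\ge2}]=\E x_o-1+\E\deg(o)/k\ge0$.\\
(ii) In $\TT$ we have $\mu(\{0\})=0$, every core facet freezes all its ridges, and $x_{u\to\sigma}>0$ whenever $u$ is the head of $\sigma$.
\end{claim}

\begin{proof}
(i) Classify the facets $\sigma$ by the number of their ridges with $x_{u\to\sigma}>0$. Facets with no such ridge have density $\E[D_o1_{D_o\ge2}]/k$. Facets with exactly one correspond to ridges with $D_u=1$. Let each remaining facet distribute a unit mass among its ridges in proportion to $x_{u\to\sigma}$. By (\ref{rec}), a ridge receives $1-x_u$ if $D_u=0$, and nothing otherwise. So these facets have density $\Pr(D_o=0)-\E x_o$. The three densities add up to $\E\deg(o)/k$, which is the identity. The inequality says that the rank is at most the number of facets.

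(ii) The assertion about heads follows by induction on the number of descendants. So no facet freezes a ridge through a tail slot. The core facets at $o$ freeze it independently, with some probability $y$. The left side of (i) is therefore that of a $\mathrm{Bin}(A,y)$ variable, namely
\begin{equation}\label{defect}
\Delta(y)=\frac{1-e^{-gy}}{1-e^{-g}}\bigl(\psi(gy)-1\bigr)\le-cy^2(1-y).
\end{equation}
By (i), $\E x_o=\Delta(y)$. Thus $x_o=0$ a.s.\ and $y\in\{0,1\}$. If $y=0$ then core ridges have $x_u>0$, so $y=1$.
\end{proof}

The \emph{discrepancy} of a set $\Lambda$ of ridges of density $p$ is the supremum of
\[
\Bigl|\E_{v\in[n]^d}(1_\Lambda(v)-p)\prod_{i=1}^d\chi_i(v)\Bigr|
\]
over complex functions $|\chi_i|\le1$ such that $\chi_i$ does not depend on $v_i$.

\begin{proposition}\label{limit}
There are sets $\cG_n\subset\cT_n$, containing $T$ whp, with the following property. Every sequence $T_n\in\cG_n$ converges locally to $\TT$, and the ridges whose ball has any given isomorphism type form a set of discrepancy $o(1)$.
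\end{proposition}

\begin{proof}
Put $\kappa=e^{-d\alpha}/b$. In a hypertree the $N$ ridges avoiding a fixed vertex can be matched to distinct facets containing them, since the corresponding determinant is nonzero. Choose each facet independently with probability $g/n$. The BK inequality \cite{BK} bounds the probability that increasing events occur disjointly by the product of their probabilities. Hence
\[
|\cT_n|(g/n)^Ne^{-\alpha N}\le(1-e^{-g})^Ne^{o(N)},\qquad\text{that is,}\qquad|\cT_n|\le(\kappa n)^Ne^{o(N)}.
\]

We next construct almost as many complexes that resemble $\TT$. Give the ridges independent types $(A_u,B_u)$ and the corresponding slots. A \emph{candidate} is a facet of $E$ with one slot chosen at each of its ridges, either in the core pattern or in the pendant pattern. Candidates of the two kinds ring at Poisson rates $1/(ng^d)$ and $1/(n(db)^d)$, so the total rate through a slot is $1+o(1)$. A candidate that rings is accepted if its slots are still vacant.

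Spencer's analysis of greedy packing \cite{Spencer} applies to this process. The candidates ringing by a fixed time $t$ locally form a branching process with Poisson$(t)$ candidates per slot. Acceptance depends only on chains of candidates with decreasing times, and there are finitely many of these. In the limit a slot is vacant at time $t$ with probability $q(t)$, where $q'=-q^k$, so $q=(1+dt)^{-1/d}$. Different slots of a ridge behave independently, and so do the slots of one or two randomly chosen candidates. Thus whp the accepted facets are locally close to $\TT$ with each slot left vacant with probability $q$. Their number is $(1-q+o(1))N$, and the acceptable candidates have total rate $(q^k+o(1))N$. By monotonicity these estimates are uniform on $[0,t]$.

Let $t\to\infty$ slowly, and stop after $N'=N-o(N)$ acceptances. A \emph{run} consists of the types and the sequence of accepted candidates. With probability $1-o(1)$ the run is typical: it converges locally to $\TT$, the slot counts have the expected means, and the product of the total rates at the $N'$ steps is $N^{N'}e^{-kN+o(N)}$. A typical run has probability
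\[
\prod_u\Pr(A=A_u)\Pr(B=B_u)\cdot(nN)^{-N'}g^{-d\alpha N}(db)^{-dbN}e^{kN+o(N)} .
\]
At most $N'!\prod_uA_u!B_u!$ runs have the same types and the same facets with the same kinds of slots. Also
\[
\prod_u\Pr(A=A_u)\Pr(B=B_u)A_u!B_u!=\Bigl(\frac{g^{g+b}(db)^{db}e^{-db}}{e^g-1}\Bigr)^Ne^{o(N)}.
\]
Since $g+b-d\alpha=1$, the typical runs among them have total probability at most $(\kappa n)^{-N'}e^{o(N)}$. A local rule recovers the kinds and types from the facets with $o(N)$ errors, so a multiset of facets admits only $e^{o(N)}$ choices of these data. Typical runs therefore yield at least $(\kappa n)^{N'}e^{-o(N)}$ multisets. By Claim \ref{mass}(ii) they have corank $o(N)$.

By Claim \ref{repair} and the upper bound on $|\cT_n|$, a fraction $e^{-o(N)}$ of all hypertrees lie within $o(N)$ changes of such a multiset. The number of ridges with a given ball changes by $O(1)$ under an exchange. By (\ref{conc}) its mean, and hence its typical value, is within $o(N)$ of the value prescribed by $\TT$.

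For the discrepancy it suffices, up to a factor $4^d$, to consider $0/1$-valued $\chi_i$. There are $2^{dn^{d-1}}$ choices. For each, the mean is $o(1)$ by symmetry, and (\ref{conc}) allows a union bound.
\end{proof}

We label the facets of $T\in\cG_n$ as core or pendant by a local rule of slowly growing radius, so that the labelled graphs converge as well.

\subsection{Exchanging facets}

A \emph{stacked ball} $G$ is obtained from a root $d$-simplex by repeatedly gluing a $d$-simplex with a new vertex onto a boundary ridge. If $G$ has $I$ interior ridges, then it has $I+1$ facets and $k+I$ vertices. A \emph{copy} of $G$ in $T$ is a map $V(G)\to[n]$ taking the facets to distinct core facets of $T$, and the interior ridges to ridges of degree $2$ in $T$. A copy is determined by its restriction to any one facet of $G$, so each facet of $T$ lies in $O_G(1)$ copies. In $\TT$, the ridge of a core slot has degree $2$ with probability $\ell$. Hence $T\in\cG_n$ contains
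\begin{equation}\label{copies}
N_G=(\alpha k!\,\ell^I+o(1))N
\end{equation}
copies of $G$.

\begin{claim}\label{swap}
Fix $G$. Let $\gamma>0$ be small, $m=\gamma N$, $n$ large and $T\in\cG_n$. Delete from $T$ the root facets of $m$ independent uniform copies of $G$, and add $m$ independent uniform facets of $E$. The expected corank of the result is $O_G(\gamma^{5/4}N)$.
\end{claim}

\begin{proof}
Keep the deleted facets as marks. The local limit is then as follows. Each copy in $\TT$ is selected independently with probability $O(\gamma)$, and each ridge receives Poisson$(k\gamma)$ new facets. The other ridges of a new facet are roots of further trees of this kind, which are independent by the discrepancy bound. Compute $x_u$ and $D_u$ without the deleted facets. We must show that $\E x_o=O(\gamma^{5/4})$.

Cancel the selection of the copies that have $o$ as an interior ridge. The branches through the core slots of $o$ are then independent and identically distributed. Let $y$ be the probability that one of them freezes $o$. Outside an event of probability $O(\gamma)$, nothing was cancelled and no new facet meets $o$ or its descendants. The degrees have bounded second moment, so Claim \ref{mass}(i) gives $\Delta(y)\ge-O(\gamma^{1/2})$. By (\ref{defect}) there are two cases.

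Suppose that $y=O(\gamma^{1/4})$. Then $\theta=\Pr(x_o=0)$ satisfies $\theta\le gy+b\theta^d+O(\gamma)$, so $\theta=O(\gamma^{1/4})$. Let $\tau$ be a new facet, and let $P$ project onto the cocycles of all the other facets present. The off-diagonal entries of $P$ between ridges of $\tau$ have mean square $O(1/n)$. Hence $P\partial\tau\ne0$ with probability at least $1-\theta-o(1)$. The expected number of new facets spanned by the other facets is thus at most $(\theta+o(1))m$. Since $T$ is independent, this bounds the corank.

Suppose that $1-y=O(\gamma^{1/2})$. The tree seen from the root facet of a copy has bounded density with respect to the tree seen from a core facet. Each ridge of a deleted facet lies in another core facet, which therefore freezes it with probability $1-O(\gamma^{1/2})$. Put back the deleted facets all of whose ridges have $x_u=0$. This does not change the $\ell^2$-cocycles, so it does not change $\E x_o$. The rule can be approximated by local ones, so in the finite complex it changes the corank by $o(N)$. Putting back the other $O(\gamma^{3/2}N)$ deleted facets gives a complex containing $T$, of corank $0$.
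\end{proof}

\section{When is a Coboundary Small?}\label{s:flat}

In this section we prove Theorem \ref{flat}. The argument adapts the swapping idea of Kahn, Koml\'os and Szemer\'edi \cite{KKS}. A cochain is much less likely to vanish on the boundary of a large stacked ball than on the boundary of a facet, and $T$ contains many such balls.

\subsection{Two estimates}

We regard a cochain $\phi$ as an alternating function on $[n]^d$. For $f:V(G)\to[n]$, let $\phi(\partial f)$ be the sum of $\phi$ over the image of the oriented boundary of $G$. It is also the sum of $\partial^*\phi$ over the images of the coherently oriented facets.

\begin{claim}\label{LO}
For $\delta,\eps>0$ there are a stacked ball $G$ and $\xi>0$ such that the following holds for large $n$. Let $\Lambda$ be a set of ridges with density $\ell\pm\xi$ and discrepancy at most $\xi$. Let $\Omega$ be the set of maps $V(G)\to[n]$ taking all interior ridges into $\Lambda$. Then $|\Omega|\le2\ell^In^{k+I}$. Moreover, if $a>0$ and $|\partial^*\phi|>2a$ on at least $\delta|E|$ facets, then $|\phi(\partial f)|\le a$ for at most $\eps|\Omega|$ maps $f\in\Omega$.
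\end{claim}

\begin{proof}
We may take $a=1$. Put $w=\partial^*\phi$. Start with the facets $\{i,\dots,i+d\}$, $0\le i<kL$. The ridges $u_j=\{jk,\dots,jk+d\}\setminus\{jk+1\}$, $0\le j<L$, are disjoint boundary ridges. Form $G$ by coning each $u_j$ with a new vertex $v_j$.

Let $a_0,a_1,a_2$ be the values of $w$ on three facets of a random $(d+1)$-simplex, with the boundary orientation. If $|a_0|>2$, then some $|a_i+a_j|$ with $i\ne j$ exceeds $1$. Each such sum has the form $\pm(w(u,v)-w(u,v'))$ for a ridge $u$ and vertices $v,v'$. Thus $\Pr(|w(u,v)-w(u,v')|>1)\ge\delta/4$ for independent uniform $u,v,v'$.

Let $q(X)$ be the largest probability of a unit interval under $X$. If $X'$ is an independent copy of $X$, then $1-q(X)\ge\frac12\Pr(|X-X'|>1)$. The Kolmogorov--Rogozin inequality \cite{Rog} states that $q(\sum X_j)\le C(\sum(1-q(X_j)))^{-1/2}$ for independent $X_j$. Let $f$ be a uniform map, and apply this inequality conditionally on the images of all vertices other than the $v_j$. Since the $f(u_j)$ are independent, $S=\phi(\partial f)$ satisfies $q(S)\le C(\delta L)^{-1/2}$.

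The function $\rho(x)=(\sin x/x)^2$ is an average of characters $e^{i\theta x}$, and $e^{i\theta S}$ is a product of functions of boundary ridges. So the discrepancy bound lets us replace the indicators of the interior ridges by $\ell$, one at a time:
\[
\E[1_\Omega\,\rho(S)]=\ell^I\,\E\rho(S)+O(I\xi),\qquad\E1_\Omega=\ell^I+O(I\xi).
\]
Now $\E\rho(S)\le Cq(S)$, and $\rho\ge1/2$ on $[-1,1]$. Choose $L$ large and then $\xi$ small.
\end{proof}

The next claim is the double sampling argument of \cite{VC}. It uses the fact that $2M$ hyperplanes cut $\R^r$ into at most $(4eM/r)^r$ faces of all dimensions, for $r\le M$.

\begin{claim}\label{sample}
Let $\Phi$ be a subset of a space of functions $\Omega\to\R$ of dimension at most $r\le m$. Suppose that each $\phi\in\Phi$ has $|\phi|\le a$ on at most $\eps|\Omega|$ points, where $\eps<1$. Take $m$ independent uniform points of $\Omega$. The probability that some $\phi\in\Phi$ has $|\phi|\le a$ on at least $s$ of them is at most $C^m\eps^{s-r}$, with $C$ absolute.
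\end{claim}

\begin{proof}
Extend the sample to $M=\lceil m/\eps\rceil$ points. Given the event, with probability at least $1/2$ the set $\{|\phi|\le a\}$ contains at most $5m$ of the $M$ points. These sets have at most $(4eM/r)^r\le C^m\eps^{-r}$ traces on the sample. After a random permutation of the sample, a given trace of size at most $5m$ contains $s$ of the first $m$ points with probability at most $2^m(5\eps)^s$.
\end{proof}

\subsection{Proof of Theorem \ref{flat}}

Given $\delta$, choose $\eps$ small, then $G$ by Claim \ref{LO} applied to $\delta/2$ and $\eps$, then $\gamma$ small, then $\beta$ small, and finally $K$ large. Put $m=\gamma N$. In this proof $O(\cdot)$ may depend on $G$, but $C$ depends only on $d$. Call $T\in\cG_n$ \emph{bad} if some $w=\partial^*\phi$ violates the conclusion, and fix such a $\phi$.

\medskip\noindent{\bf An experiment.} Given a bad $T$, make the following choices.
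\begin{enumerate}
\item Choose copies $f_1,\dots,f_m$ of $G$, each uniform among the copies that share no facet with the earlier ones. Delete all their facets. The interior ridges of these copies, which we call \emph{open}, now have degree $0$.
\item For each open ridge add a \emph{plug}: a uniform facet containing it and no other open ridge. Call the result $X$. It has $N-m$ facets.
\item Choose independent uniform facets $\tau_1,\dots,\tau_m\in E$.
\end{enumerate}
Change $\phi$ on the open ridges to get a cochain $\phi'$ such that $w'=\partial^*\phi'$ vanishes on the plugs. Then $w'$ differs from $w$ on $O(\gamma|E|)$ facets, and $V=X\cap\supp w'$ has size at most $\beta N$. Also $\phi'(\partial f_i)=\phi(\partial f_i)=0$ for all but $\beta N$ indices $i$. Put $Q=\{i:|w'(\tau_i)|\le1\}$. With probability at least $1/2$ the outcome is \emph{good}, meaning that
\begin{itemize}
\item[(a)] each plug had $(1-O(\gamma))n$ possible values;
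\item[(b)] $X\cup\{\tau_1,\dots,\tau_m\}$ has corank at most $r=O(\gamma^{5/4}N)$;
\item[(c)] $|Q|\ge\delta m/2$.
\end{itemize}
For (a), a given $(d-2)$-face lies in an interior ridge of $O(n)$ copies. By the Chernoff bound, whp every such face lies in $O(\gamma n)$ open ridges. For (b), couple the $f_i$ with independent copies, with $O(\gamma m)$ expected disagreements. By Claim \ref{swap} and Markov's inequality, with probability $0.9$ all but $O(\gamma^{5/4}N)$ of the $\tau_i$ avoid the open ridges and are independent modulo the undeleted facets. Adding the plugs preserves independence, as each has a private ridge. Item (c) is the law of large numbers.

A good outcome has probability at most $(4/(N_Gn^I|E|))^m$. By (\ref{copies}), each bad $T$ therefore has at least
\begin{equation}\label{outcomes}
C^{-m}(\ell^In^{k+I}N)^m
\end{equation}
good outcomes.

\medskip\noindent{\bf Counting records.} The \emph{record} of a good outcome is $(X,\tau_1,\dots,\tau_m,V,Q)$. By (b) and Claim \ref{repair}, the multiset $X\cup\{\tau_i\}$ has at most $|\cT_n|(ekN/r)^{2r}\le|\cT_n|e^m$ values. There are at most $N^m$ ways to pick out the $\tau_i$, at most $e^m$ choices of $V$, and $2^m$ choices of $Q$. So there are at most $|\cT_n|(CN)^m$ records.

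\medskip\noindent{\bf Decoding.} Fix a record. Together with $f_1,\dots,f_m$ it determines $T$ and the outcome, because the plugs are the facets of $X$ at the open ridges. Let $\Lambda$ be the set of ridges of degree $1$ in $X$. It differs from the corresponding set for $T$ in $O(\gamma N)$ ridges. So Claim \ref{LO} applies to it, and each $f_i$ lies in the resulting set $\Omega$.

Consider $\partial^*$ as a map from $(\ker\partial^*)^\perp$ to functions on $(X\setminus V)\cup\{\tau_i:i\in Q\}$. Its nullity is at most $r+\beta N+m-|Q|\le(1-\delta/3)m$. By (\ref{luck}), for a small constant $\eta$ the singular vectors with singular value below $\eta$ span a space $\Phi_0$ of dimension at most $(1-\delta/4)m$. This space depends only on the record. Modulo $\ker\partial^*$, which affects none of the sums below, we can write
\[
\phi'=\phi_0+\phi_1,\qquad\phi_0\in\Phi_0,\qquad\|\phi_1\|^2\le m/\eta^2 .
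\]
The degrees of $T$ are uniformly integrable. So for a large constant $a_0$, at most $\delta m/10$ facets of $T$ contain a ridge with $|\phi_1|>a_0$. With $a=k(I+1)a_0$, it follows that $|\phi_0(\partial f_i)|\le a$ for at least $(1-\delta/8)m$ indices $i$. On the other hand $\|\partial^*\|=\sqrt n$, so $\|\partial^*\phi_1\|^2\le nm/\eta^2$. For large $K$ this gives $|\partial^*\phi_0|>K/2\ge2a$ on at least $\delta|E|/2$ facets.

By Claims \ref{LO} and \ref{sample}, the number of possible $(f_1,\dots,f_m)$ is at most $(C\ell^In^{k+I}\eps^{\delta/8})^m$. Comparing with (\ref{outcomes}), the number of bad hypertrees is at most $|\cT_n|(C\eps^{\delta/8})^m$. Since $C$ depends only on $d$, this is $o(|\cT_n|)$ for small $\eps$. \qed

\subsection{Fundamental coboundaries}

For $\sigma\in T$, let $w_\sigma\in\cB$ be the coboundary equal to $1$ on $\sigma$ and to $0$ on the rest of $T$. Its support is the set of facets that can replace $\sigma$ in $T$.

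\begin{claim}\label{dich}
For every $\delta>0$ there is $C_0$ such that whp all but $\delta N$ facets $\sigma\in T$ satisfy $\|w_\sigma\|^2\le C_0n$ or $|\supp w_\sigma|\ge|E|/2$.
\end{claim}

\begin{proof}
For a pendant facet of $\TT$, the required cochain is $\pm1$ on the head and its descendants, and $0$ elsewhere. So the first alternative holds for all but $\delta N/2$ pendant facets, if $C_0$ is large.

Suppose that $\delta N/2$ core facets have $|\supp w_\sigma|<|E|/2$, and call them sparse. By Theorem \ref{flat} and scaling, a combination of at most $\beta N$ of the $w_\sigma$ has support of density below $\delta/20$ or at least $1-\delta/20$. The support of a generic combination is the union of the supports. By induction, the supports belonging to any $\beta N$ sparse facets have a union of density below $\delta/20$.

Apply Claim \ref{swap} with $G$ a simplex and $\gamma<\beta$ small. Whp at least $\delta m/4$ sparse facets are deleted, while at most $\delta m/10$ new facets lie in the union of their supports. The corank is then at least $\delta\gamma N/10$, a contradiction for small $\gamma$.
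\end{proof}

\section{Homology of $T$}\label{s:hom}

Let $W$ be the $T\times E$ matrix $W(\sigma,\tau)=w_\sigma(\tau)$. Thus $\partial\tau=\sum_\sigma W(\sigma,\tau)\partial\sigma$. Write $s_1\ge s_2\ge\cdots$ for singular values. Our aim is the following bound.

\begin{proposition}\label{inverse}
For every $\eps>0$ there is $C_1$ such that the following holds for large $n$ with probability at least $1-\eps$. There are $R\subset T$ and $Y\subset E$ with $|R|\le\eps N$, $|E\setminus Y|\le\eps|E|$ and
\[
s_j\bigl(W[T\setminus R,Y]\bigr)\le\sqrt n\,(2N/j)^{C_1}\qquad\text{for all }j\le N.
\]
\end{proposition}

As in \cite{RV}, we separate concentrated vectors from spread ones, and treat the latter through the distance from a facet to the span of others. Here the concentrated vectors are absorbed into $R$ and $E\setminus Y$. These two sets will turn out to be harmless because the boundary matrix is integral.

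\subsection{Spread vectors}

For $x\in\R^S$, let $x_{(1)}\ge x_{(2)}\ge\cdots$ be the \emph{squares} of its coordinates, and put $t_i=\sum_{l>i}x_{(l)}$. For $M\ge1$, call $x$ \emph{$(M,p,\rho)$-spread} if $ix_{(i)}\le M(t_i+\rho)$ for all $1\le i\le p$. In this case $t_{i-1}+\rho\le(1+1/i)^M(t_i+\rho)$, and hence
\begin{equation}\label{spread}
|S|\,x_{(p)}+\rho\ \ge\ t_p+\rho\ \ge\ \Bigl(\frac{i+1}{p+1}\Bigr)^Mt_i\qquad(0\le i\le p).
\end{equation}

\begin{claim}\label{gauss}
(i) Let $x$ be a standard Gaussian vector in a subspace of $\R^S$ of dimension $r\ge1$, with coordinate variances at most $v$. With probability at least $1/8$ we have $\|x\|^2\le8r$ and $t_i\ge r/8$ for $i=\lfloor r/768v\rfloor$.\\
(ii) Suppose that, with probability at least $1/8$, a centered random vector in $\R^S$ has at least $\pi|S|$ coordinates of square at least $a$. Then for any $\xi>0$, at least $(\pi-9\xi)|S|$ coordinates have variance at least $\xi a$.
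\end{claim}

\begin{proof}
(i) The events $\|x\|^2<r/4$, $\sum x_s^4>12vr$ and $\|x\|^2>8r$ have probabilities at most $1/2$, $1/4$ and $1/8$. Outside them, $t_i\ge r/4-\sqrt{12ivr}$.
(ii) By Markov's inequality, the coordinates of smaller variance contribute more than $9\xi|S|$ such squares with probability at most $1/9$.
\end{proof}

\subsection{Trimming}

A ridge is \emph{free} in $R$ if it lies in exactly one facet of $R$.

\begin{claim}\label{free}
For every small $\eps>0$ there is $\xi>0$ such that whp every $R\subset T$ with $\eps N\le|R|\le2\eps N$ has at least $\xi N$ free ridges.
\end{claim}

\begin{proof}
Fix a small $p=p(d)<1/d$. Let $R$ be a counterexample of size $s$ in $T\in\cG_n$. Call two facets adjacent if they share a ridge. If $\xi$ is small, then for all but $p^3s$ facets of $R$ the neighborhood of radius $p^{-3}$ in $T$ has an acyclic incidence graph and contains no free ridge of $R$. Around each such facet, $R$ contains a $k$-regular tree of that depth.

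Mark the facets of $R$ independently with probability $p$. Let $q$ be the number of components of the unmarked facets. Let $l$ be the number of marked facets all of whose ridges lie in unmarked facets. A branch of the regular tree fails to contain an unmarked path of full depth with probability at most $2p$. Thus $\E q\le(2p)^ks+2p^3s\le10p^3s$, while $\E l\ge ps/2$. So some marking has $l\ge ps/4+q/p$.

We count the configurations that can arise. There are at most $\binom{|E|}{q}\binom{kna}{a-q}\le\binom{|E|}q(kn)^{a-q}e^a$ sets of $a\le s$ facets with $q$ components. By the Kruskal--Katona theorem, the ridges of such a set support at most $C\eps^{k/d}nN$ facets, among which the $l$ marked ones must lie. By (\ref{contain}), the expected number of configurations in $T$ with given $s,a,q,l$ is at most
\[
C^s\,\frac{N^q}{q!}\,\frac{(\eps^{k/d}N)^l}{l!}\le C^s\eps^{l/d-q}\le(C\eps^{p/4d})^s,
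\]
where $C=C(d)$. For small $\eps$ the sum over all parameters is $o(1)$.
\end{proof}

\begin{claim}\label{trimR}
For every small $\eps>0$ there is $M$ such that whp there is $R\subset T$ with $|R|\le\eps N$ and the following property. For every $z\in\R^T$, the restriction of $z$ to $T\setminus R$ is $(M,\eps N,\|\partial z\|^2)$-spread.
\end{claim}

\begin{proof}
Start with $R=\emptyset$. While $|R|<\eps N$ and some $z$ violates the condition at an index $i$, scale $z$ so that the $i$th largest square on $T\setminus R$ equals $M$, and move these $i$ coordinates into $R$. The violation means that $t_i+\|\partial z\|^2<i$.

Suppose we reach $\eps N\le|R|\le2\eps N$. Let $q(\sigma)$ and $q(u)$ be the sums of $z(\sigma)^2$ and of $(\partial z)(u)^2$ over all the chains used. Then $q\ge M$ on $R$, and $\sum_{\sigma\notin R}q(\sigma)+\sum_uq(u)\le|R|$. If $u$ is free in $R$ and has degree at most $D$ in $T$, then Cauchy--Schwarz gives
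\[
M\le D\Bigl(q(u)+\sum_{\sigma\ni u,\ \sigma\notin R}q(\sigma)\Bigr).
\]
So there are at most $kD|R|/M$ such ridges. At most $kN/D$ ridges have larger degree. Choosing $D$ and then $M$ large contradicts Claim \ref{free}.
\end{proof}

For $F\subset E$, let $\cB(F)$ be the space of coboundaries vanishing on $F$. Call $F$ \emph{$\delta$-flat} if every $w\in\cB(F)$ satisfies the implication in Theorem \ref{flat}, with $K=K(\delta)$. Write $\|w\|_Y$ for the Euclidean norm of $w|_Y$.

\begin{claim}\label{trimY}
For every small $\eps>0$ there is $M$ such that each $(\eps/3)$-flat set $F$ has an associated set $Y\subset E$ with the following properties.\\
(i) $|E\setminus Y|\le C\eps|E|$, where $C=C(d)$.\\
(ii) $w(\tau)^2\le(3k/n)\|w\|_Y^2$ for all $w\in\cB$ and $\tau\in Y$.\\
(iii) For $w\in\cB(F)$, the vector $w|_Y$ is $(M,\eps|E|,0)$-spread. If it is nonzero, then $|\supp w|\ge|E|/2$.
\end{claim}

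\begin{proof}
Put $\theta=2^{-k-1}$. Given $X\subset E$, call a set of $j\le k$ vertices \emph{heavy} if at least a $\theta^{k-j}$ fraction of the facets containing it lie in $X$. Let $Y(X)$ be the set of facets with no heavy subset. It is disjoint from $X$, it decreases with $X$, and by Markov's inequality it misses at most $C|X|$ facets. A set that is not heavy has at most $\theta n$ heavy one-vertex extensions. So for $\tau\in Y(X)$ there are at least $n/3$ vertices $v\notin\tau$ such that all facets of $\tau\cup v$ lie in $Y(X)$. A coboundary sums to zero on the boundary of $\tau\cup v$, and (ii) follows.

Let $K=K(\eps/3)$ and $M=100K^2$, and start with $X=\emptyset$. While $|X|<\eps|E|$ and some $w\in\cB(F)$ violates the spread condition on $Y(X)$ at an index $i$, scale $w$ as in the previous proof and add its $i$ largest coordinates in $Y(X)$ to $X$.

Suppose we reach $\eps|E|\le|X|\le2\eps|E|$. Let $w$ be the combination of the vectors used, with independent standard Gaussian coefficients. It has variance at least $M$ on each facet of $X$, and $\E\|w\|^2_{Y(X)}\le|X|$. So some realization has $|w|>K$ on half of $X$, and $|w|\le1$ on all but $4\eps|E|$ facets of $Y(X)$. This contradicts flatness. Hence the process stops with (i) and the spread condition satisfied. A nonzero spread vector has at least $\eps|E|$ nonzero coordinates, so the last assertion follows from flatness by scaling.
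\end{proof}

\subsection{Proof of Proposition \ref{inverse}}

We may assume that $\eps$ is small. Put $\delta=\eps/16$. Choose $\eps_1$, $\delta_1$ and $\beta$ in this order, each sufficiently small in terms of the preceding constants. The constant $C_1$ is chosen last. Let $J=\beta N$, let $\sigma_1,\dots,\sigma_J$ be distinct uniformly random facets of $T$, and put
\[
\Sigma=\{\sigma_1,\dots,\sigma_J\},\qquad F=T\setminus\Sigma,\qquad\cB_i=\cB(T\setminus\{\sigma_1,\dots,\sigma_i\}).
\]
Whp $F$ is both $(\eps_1/3)$-flat and $\delta_1$-flat, and we work on this event. Let $R=R(T)$ be given by Claim \ref{trimR} for $\eps$, and $Y=Y(F)$ by Claim \ref{trimY} for $\eps_1$. Let $M$ be the larger of the two exponents. Define
\[
r_i=\dim\cB_i|_Y,\qquad L_i(\tau)=\sup\{w(\tau)^2:w\in\cB_i,\ \|w\|_Y^2\le n\}.
\]
We use the uniformity of $T$ in the following form: given $F$ and all $\sigma_l$ with $l\ne i$, the facet $\sigma_i$ is uniform on $\supp w_{\sigma_i}$, a set determined by these data.

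\medskip\noindent{\bf Step 1: $L_i(\sigma_i)$ is rarely small.} Suppose that $r_i\ge1$. Take a standard Gaussian vector in $\cB_i|_Y$, lift it linearly to $\cB_i$, and multiply by $\sqrt n$ to get $w$. Apply Claim \ref{gauss}(i) with $v=3k/n$, and then (\ref{spread}). With probability at least $1/8$ we get $w^2\ge c(r_i/N)^{M+1}$ on $\eps_1|E|$ facets. By $\delta_1$-flatness the same holds, with a smaller $c$, on $(1-\delta_1)|E|$ facets. The variance of $w(\tau)$ is at most $L_i(\tau)$. So by Claim \ref{gauss}(ii), for a suitable $c_1>0$ the set
\[
Z_i=\{\tau:L_i(\tau)<c_1(r_i/N)^{M+1}\}
\]
has size at most $10\delta_1|E|$. If $r_i=0$ then $Z_i$ is empty.

Call $i$ \emph{unlucky} if $\sigma_i\in Z_i\cap Y$. By Claim \ref{trimY}(iii), $\sigma_i\in Y$ is possible only if $|\supp w_{\sigma_i}|\ge|E|/2$. Reveal $F,\sigma_J,\dots,\sigma_1$ in this order. The set $Z_i$ is known before $\sigma_i$, so each index is unlucky with conditional probability at most $20\delta_1$. Let $\mathcal U$ be the event that, for some $h\le J$, at least $\delta h/8$ of the indices $i\le h$ are unlucky. Then
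\begin{equation}\label{unlucky}
\Pr(\mathcal U)\le\sum_{h\ge1}2^h(20\delta_1)^{\delta h/8}\le\eps\delta/12 .
\end{equation}

\medskip\noindent{\bf Step 2: $\Sigma$ is a fair sample.} Let $C_0$ be given by Claim \ref{dich} for $\eps_1$. Call $\sigma\in\Sigma$ \emph{lost} if $\sigma\notin Y$ and $\|w_\sigma\|^2>C_0n$. By that claim and uniformity, the expected number of lost facets is at most $C\eps_1J$, with $C=C(d)$. So with probability at least $1-\eps/3$,
\begin{itemize}
\item[(a)] at most $\delta J/2$ facets are lost.
\end{itemize}
There is also a constant $c_2>0$ such that whp
\begin{itemize}
\item[(b)] if $z\in\R^T$ has $|z|\ge a$ on $\eps N$ facets and $\|\partial z\|^2\le c_2a^2N$, then $|z|\ge a/2$ on $2\delta J$ facets of $\Sigma$.
\end{itemize}
Indeed, $\mu(\{0\})=0$. So for any $\xi>0$ there is $\eta>0$ such that the singular vectors of $\partial$ on $\R^T$ with singular value below $\eta$ span a space of dimension at most $\xi N$. As $z_0$ ranges over this space, there are at most $(4e/\xi)^{\xi N}$ sets $\{|z_0|\ge1\}$. For small $\xi$, the Chernoff bound shows that whp each of them of size at least $\eps N/2$ contains $\eps J/4$ facets of $\Sigma$. Now write $z=z_0+z_1$ with $\|z_1\|\le\|\partial z\|/\eta$. For small $c_2$ we have $|z_1|>a/4$ on at most $\eps J/8$ facets. Applying the previous statement to $\{|z_0|\ge3a/4\}$ gives (b).

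\medskip\noindent{\bf Step 3: a large singular value forces bad luck.} Fix $T$ and $\Sigma$ satisfying (a) and (b), so that only the order of $\Sigma$ is random. Suppose that $s_j(W[T\setminus R,Y])>\sqrt n\,\Theta$ for some $j\le J$, where $\Theta=(2N/j)^{C_1}$. Then there is a $j$-dimensional space of chains $z=Wy/\sqrt n$, with $y$ supported on $Y$ and $\|y\|\le\|z\|_{T\setminus R}/\Theta$. Since $\partial z=\partial y/\sqrt n$, these chains satisfy
\begin{equation}\label{pair}
\|\partial z\|\le\|z\|_{T\setminus R}/\Theta,\qquad|\langle w,z\rangle|\le\|w\|_Y\|z\|_{T\setminus R}/(\sqrt n\,\Theta)\quad(w\in\cB).
\end{equation}

Let $i\le h=\lceil j/2\rceil$ and condition on $\sigma_1,\dots,\sigma_{i-1}$. The chains of our space that vanish on these facets form a subspace of dimension at least $j/2$. Let $z$ be a standard Gaussian vector in it, for the norm $\|\cdot\|_{T\setminus R}$. Apply Claim \ref{gauss}(i) with $v=1$, and then (\ref{spread}). If $C_1$ is large, then with probability at least $1/8$ we have $z^2\ge c(j/N)^{M+1}$ on $\eps N$ facets and $\|\partial z\|^2\le8j/\Theta^2$, so that (b) applies. By Claim \ref{gauss}(ii), there are at least $\delta J$ facets $\sigma\in\Sigma$ for which $z(\sigma)$ has variance at least $c(j/N)^{M+1}$.

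For each such $\sigma$, some unit vector $z$ of the subspace has $z(\sigma)^2\ge c(j/N)^{M+1}$. If $\sigma_i=\sigma$, then $\langle w,z\rangle=w(\sigma)z(\sigma)$ for all $w\in\cB_i$, and (\ref{pair}) gives
\begin{equation}\label{tiny}
L_i(\sigma_i)\le C(N/j)^{M+1}\Theta^{-2},
\end{equation}
where $C$ does not depend on $C_1$. For large $C_1$ the right side is below $1/C_0$, which forces $\|w_\sigma\|^2>C_0n$. So by (a), with conditional probability at least $\delta/2$ the facet $\sigma_i$ lies in $Y$ and satisfies (\ref{tiny}).

Hence, with probability at least $\delta/4$, this happens for at least $\delta h/4$ indices $i\le h$. The coboundaries $w_{\sigma_l}$ with $\sigma_l\in Y$ are independent on $Y$. So the later half of these indices have $r_i\ge\delta j/16$, and for large $C_1$ they are unlucky by (\ref{tiny}). Thus $\mathcal U$ has conditional probability at least $\delta/4$.

By (\ref{unlucky}), the pairs $(T,\Sigma)$ considered in this step have probability at most $\eps/3$. This proves the bound for all $j\le J$. For $j>J$ it follows from $s_j\le s_J$, after increasing $C_1$. \qed

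\subsection{Proof of convergence}

For a vertex $v$, let $\bA$ be the $N\times N$ signed incidence matrix whose rows are the facets of $T$ and whose columns are the ridges avoiding $v$. Then $|H_{d-1}(T;\Z)|=|\det\bA|$ by \cite{kalai}, and $\bA^{-1}(u,\sigma)=\pm w_\sigma(u\cup v)$. Only $o(N)$ ridges were dropped. So for $T\in\cG_n$ the distribution of the $s_j(\bA)^2$ converges to $\mu$, uniformly in $v$, and $\sum_js_j(\bA)^2\le kN$. By (\ref{luck}) and Claim \ref{mass}(ii), $h_d$ is finite. For each $\eta>0$,
\[
\frac1N\log|\det\bA|\le\frac1{2N}\sum_j\log(s_j(\bA)^2+\eta)\longrightarrow\frac12\int\log(\lambda+\eta)\,d\mu .
\]
Letting $\eta\to0$ gives the upper bound.

For the lower bound take $R,Y$ from Proposition \ref{inverse}. Let $W_v$ consist of the columns of $W_0=W[T\setminus R,Y]$ whose facets contain $v$. The average of $W_vW_v^*$ over $v$ is $(k/n)W_0W_0^*$. By concavity of $\log\det$, the average of $\log\det(1+t^2W_vW_v^*)$ is at most
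\[
\sum_{j\le N}\log\bigl(1+kt^2(2N/j)^{2C_1}\bigr)\le\eps N/3
\]
for a small constant $t\in(0,1)$. So we can choose $v$ such that $\sum_j\log^+(ts_j(W_v))\le\eps N$ and the set $U=\{u:u\cup v\notin Y\}$ of columns of $\bA$ has size at most $3\eps N$.

The matrix $\bA$ has a nonsingular submatrix $\bA_1$ of order $p\le|R|+|U|\le4\eps N$ whose rows include $R$ and whose columns include $U$. To find it, pivot on a maximal nonsingular submatrix of $\bA[R,U]$. The remaining rows of $R$ and columns of $U$ then meet in a zero block, and we choose independent columns for the former and independent rows for the latter.

Let $\bA_2$ be the complementary submatrix of $\bA^{-1}$. By Jacobi's identity and the integrality of $\bA_1$,
\[
|\det\bA|=|\det\bA_1|/|\det\bA_2|\ge1/|\det\bA_2| .
\]
Up to the signs of its rows, $\bA_2$ is a submatrix of $W_v^*$ as well as of $\bA^{-1}$. Therefore
\[
\log|\det\bA_2|\le\eps N+\sum_{j\le N-p}\min\{\log s_j(\bA^{-1}),\log(1/t)\}.
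\]
Extending the sum to all $j\le N$ costs at most $\sum_{j\le p}s_j(\bA)\le2\sqrt{k\eps}\,N$. The function $\min\{-\frac12\log\lambda,\log(1/t)\}$ is continuous and bounded above, so the extended sum is at most $(-h_d+o(1))N$. Thus, with probability at least $1-\eps-o(1)$,
\[
\log|\det\bA|\ge\bigl(h_d-\eps-2\sqrt{k\eps}-o(1)\bigr)N .
\]
As $\eps$ is arbitrary, the convergence in Theorem \ref{main} follows. \qed

\section{Positivity of $h_d$}\label{s:pos}

Let $T_n\in\cG_n$ and $\eta>0$. Give a matching in the incidence graph of $T_n$ the weight $\eta^j$ if it misses $j$ ridges, and let $Z_n(\eta)$ be the total weight. By Godsil's theorem \cite{God}, the probability that the weighted random matching misses $u$ is the diagonal entry of $\eta(\partial\partial^*+\eta)^{-1}$ at the root of the tree of self-avoiding paths from $u$. Edge probabilities are computed on the same trees, and these trees also converge to $\TT$. Integrating $\frac{d}{d\eta}\log Z_n$ from $\infty$ gives
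\[
\frac1N\log Z_n(\eta)\longrightarrow\int\log(\lambda+\eta)\,d\mu .
\]
In the limit, $\sigma$ is matched to $u$ with probability $a_{u\to\sigma}/(1+\sum_{u'\in\sigma}a_{u'\to\sigma})$. Here $a_{u\to\sigma}$ is the diagonal entry of $(\partial\partial^*+\eta)^{-1}$ at $u$ after $\sigma$ is deleted, and
\begin{equation}\label{cavity}
\frac1{a_{u\to\sigma}}=\eta+\sum_{\sigma'\ni u,\ \sigma'\ne\sigma}\Bigl(1+\sum_{u'\in\sigma'\setminus u}a_{u'\to\sigma'}\Bigr)^{-1}.
\end{equation}

Put $\varphi(x)=-x\log x+(1-x)\log(1-x)$. Consider a fractional matching $(m_e)$ of a bipartite graph that leaves mass $m_v$ uncovered at each vertex $v$. Lelarge's inequality \cite{Lel}, which extends results of Schrijver and Gurvits, states in our normalization that
\[
\log Z_n(\eta)\ge\log\eta\sum_{\text{ridges }u}m_u+\sum_e\varphi(m_e)-\sum_vm_v\log m_v .
\]
The last two terms together are at least $\frac12\sum_vS(p_v)$, where $p_v$ is the probability vector $(m_v,(m_e)_{e\ni v})$ and $S(p)=\sum_i\varphi(p_i)$. The function $\varphi$ is strictly concave on $[0,1/2]$, vanishes at both ends of this interval, and satisfies $\varphi(1-x)=-\varphi(x)$. Hence $S(p)\ge0$, with strict inequality if $p$ has three positive entries. Apply the inequality to the marginals of the random matching, and let $n\to\infty$. With $\sigma$ a core facet of $\TT$, we get
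\[
\int\log(\lambda+\eta)\,d\mu\ge\int\frac{\eta\log\eta}{\lambda+\eta}\,d\mu+\frac\alpha2\,\E S(p_\sigma).
\]
As $\eta\to0$ the left side tends to $2h_d$. The integral on the right tends to $0$, because its integrand is dominated by $1+|\log\lambda|$.

Suppose that $h_d\le0$. Then $\E S(p_\sigma)\to0$. The $k\ge3$ variables $a_{u\to\sigma}$ are independent copies of one variable $a$. The density of missed ridges tends to $0$, hence so does that of missed facets, and therefore $a\to\infty$ in probability. By Claim \ref{mass}(ii), $\eta a\to x_{u\to\sigma}=0$. If all $k$ copies lie in an interval $[t,Ct]$ with $t\ge1$, then $S(p_\sigma)$ is bounded below in terms of $C$. It follows that $\sup_t\Pr(t\le a\le Ct)\to0$ for every fixed $C$.

Given $\pi\in(0,1)$, we can therefore choose $t=t(\eta)$ such that $a/t$ converges in law to $0$ with probability $\pi$ and to $\infty$ with probability $1-\pi$. Necessarily $t\to\infty$ and $\eta t\to0$. Multiply (\ref{cavity}) by $t$. A facet in a tail slot of $u$ contributes $o(1)$, because $\eta a_{u'\to\sigma'}\ge x_{u'\to\sigma'}>0$ at its head $u'$. The contribution of a core facet tends to $\infty$ with probability $\pi^d$, and to $0$ otherwise. The number of core facets at $u$ has finite mean, so $\pi\le C\pi^d$. Since $d\ge2$, this fails for small $\pi$. Thus $h_d>0$, and Theorem \ref{main} is proved. \qed

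\section{Concluding Remarks}\label{s:rem}

Theorem \ref{main} shows that exponentially large torsion is the rule among hypertrees, and it identifies the rate. We have no closed form for $h_d$. Formula (\ref{kalai}) and the count in the proof of Proposition \ref{limit} give $h_d\le\frac12(d\alpha+\log b)$; for instance $h_2<0.087$.

Our argument shows that the proportion of $\Z$-acyclic hypertrees tends to $0$, but it gives no rate, because Section \ref{s:hom} resamples one facet at a time. We conjecture that this proportion is $e^{-\Theta(n^d)}$. It would also be interesting to know whether the exceptional sets in Proposition \ref{inverse} are needed. Is the least singular value of $\bA$ at least $n^{-C}$ whp?

\end{document}
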